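\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title{Maximal surfaces and uncountably many $G_2$-metrics\\ with Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $G_2$-structures that are invariant under the group $SO(4)$ of octonion automorphisms preserving a quaternion subalgebra. We show that torsion-free structures of this kind are produced by a single scalar equation, which is the maximal surface equation in a Lorentzian $3$-manifold. We then solve a Dirichlet problem for this equation with no smallness assumption, and prove that the solutions extend smoothly over the singular orbits. By taking limits, we obtain uncountably many pairwise non-homothetic complete metrics on $S^3\times\RR^4$ with holonomy $G_2$, Euclidean volume growth, and the same cohomology class of the $3$-form. Finally, we show that these metrics degenerate to a complete space that is not a cone and has one singular point, with tangent cone the Bryant--Salamon cone over $S^3\times S^3$.
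\end{abstract}

\tableofcontents

\section{Introduction}

The first complete metrics with holonomy $G_2$ were found by Bryant and Salamon in 1989 \cite{BS}, and the first compact ones by Joyce a few years later \cite{Joyce}. Such metrics are Ricci-flat, and they correspond to $G_2$-structures with vanishing torsion. In the language of Grigorian \cite{Grig}, the holonomy is contained in $G_2$ precisely when the octonion bundle has a nonzero parallel section. As emphasized in \cite{Grig}, the basic difficulty of the subject is that there is no counterpart of Yau's theorem \cite{Yau}. Calabi--Yau metrics come from one scalar equation with a maximum principle, whereas the torsion-free condition is a system. The known complete metrics with holonomy $G_2$ come either from ordinary differential equations or from perturbing a nearly exact solution.

The contrast is particularly clear for metrics with Euclidean volume growth, which are the possible bubbles in non-collapsing degenerations. To our knowledge, the published examples with holonomy $G_2$ are those of Bryant and Salamon and of Foscolo, Haskins and Nordstr\"om \cite{FHN1}. They have cohomogeneity one and are asymptotically conical, and up to scale there are countably many of them. Karigiannis and Lotay \cite{KL} proved that the Bryant--Salamon metrics are rigid among asymptotically conical metrics with the same cone. Continuous families are known when the volume growth is smaller \cite{BGGG,FHN1,FHN2,FHN3}. In the Calabi--Yau case, on the other hand, Li \cite{Li}, Conlon and Rochon \cite{CR}, and Sz\'ekelyhidi \cite{Sz} have used the Monge--Amp\`ere equation to find many further metrics with Euclidean volume growth. Langlais and Majewski \cite{LM} have found families of such metrics that degenerate to a space with a conical singularity.

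The aim of this paper is to find a scalar equation for a class of $G_2$-structures of cohomogeneity two, and to use it to prove the following.

\begin{theorem}\label{main}
For every $v>0$ there is a complete $SO(4)$-invariant torsion-free $G_2$-structure on $S^3\times\RR^4$, with metric $g_v$, such that the following hold.
\begin{enumerate}
\item The holonomy of $g_v$ is $G_2$. Every ball of radius $\rho$ has volume at least $c\rho^7$, where $c>0$ is an absolute constant.
\item There is an invariant associative $3$-sphere of volume $8\pi v$ that generates $H_3$.
\item No two of the $g_v$ are equivariantly homothetic, and they form uncountably many homothety classes of Riemannian metrics.
\item Every sequence $v_j\to0$ has a subsequence along which $g_{v_j}$ converges, in the pointed Gromov--Hausdorff sense, to a complete space with exactly one singular point. The tangent cone there is the cone over the homogeneous nearly K\"ahler $S^3\times S^3$, and the space is not itself a cone.
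\end{enumerate}
\end{theorem}

After rescaling, all the $3$-forms have the same class in $H^3(S^3\times\RR^4)$, while $H^4=0$. Hence the periods of $\varphi$ and $\ast\varphi$ do not determine a $G_2$-metric with Euclidean volume growth, even up to countable ambiguity.

In Section \ref{secG2} we recall some properties of $G_2$-structures and describe the invariant forms on the principal orbit $S^2\times S^3$. The same orbit was used by Foscolo and Haskins \cite{FH} for nearly K\"ahler structures. In Section \ref{secTors} we associate a $3$-form to a positive function $u(R,a)$, and show that it is a torsion-free $G_2$-structure if
\begin{equation*}
\frac{\partial}{\partial R}\frac{u_R}{\sqrt Q}-\frac{\partial}{\partial a}\frac{u_a}{\sqrt Q}=\frac{R^2}{3u\sqrt Q},\qquad Q=u_R^2-u_a^2-R^2 .
\end{equation*}
This says that the graph of $u$ is a maximal surface in a Lorentzian $3$-manifold. A different link between $G_2$-structures and maximal submanifolds was found by Baraglia \cite{Bara} and Donaldson \cite{Don}, and other symmetry reductions are studied in \cite{AS,AT}.

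In Section \ref{secBar} we give two explicit families of barriers. In Section \ref{secDir} we solve the Dirichlet problem, using Bartnik's theory \cite{Bartnik} and Rad\'o's classical argument for minimal graphs, and we prove three monotonicity properties of the solution. In Section \ref{secReg} we show that the solution closes up smoothly. For this, the equation is rewritten as a quasilinear equation on $\RR^{13}$. Finally, in Section \ref{secComp} we let the boundary go to infinity while the boundary values are tuned to keep a fixed scale in the interior. This step is in the spirit of Hardt and Simon \cite{HS}. The scalar equation may degenerate in the limit, so here we estimate the curvature of the $7$-manifold instead.

\begin{description}
\item[Conventions] We write $\psi=\ast\varphi$, with the orientation used in \cite{Grig}. The triple $(i,j,k)$ is always a cyclic permutation of $(1,2,3)$. The positive constants $c$ and $C$ may change from line to line.
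\end{description}

\section{$G_2$-structures}\label{secG2}

A $3$-form on a $7$-manifold is \emph{positive}, or is a $G_2$-structure, if at each point there is a coframe in which
\begin{equation}\label{std}
\varphi=e^{123}+e^1\wedge\sigma_1+e^2\wedge\sigma_2-e^3\wedge\sigma_3 ,
\end{equation}
where $\sigma_1=e^{45}+e^{67}$ and $\sigma_2+i\sigma_3=(e^4+ie^5)\wedge(e^6+ie^7)$. We call such $(\sigma_1,\sigma_2,\sigma_3)$ a \emph{standard triple}. The coframe is orthonormal for the associated metric, and
\begin{equation}\label{stdpsi}
\psi=\tfrac12\sigma_1^2+e^{23}\wedge\sigma_1+e^{31}\wedge\sigma_2-e^{12}\wedge\sigma_3 .
\end{equation}
The structure is torsion-free if and only if $d\varphi=d\psi=0$ \cite{FG}. In that case the parallel sections of the octonion bundle $\RR\oplus TM$ form a subalgebra of $\mathbb{O}$, isomorphic to $\RR$, $\mathbb{C}$, $\HH$ or $\mathbb{O}$ \cite[Section 7]{Grig}. In the last case the metric is flat. If $M$ is simply connected, then the holonomy is $G_2$ if and only if this subalgebra is $\RR$ \cite{Bryant}.

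Write $\im\mathbb{O}=\im\HH\oplus\HH$, with points $(y,q)$. The group $SO(4)=Sp(1)\cdot Sp(1)$ acts by $(y,q)\mapsto(p_2y\bar p_2,p_1q\bar p_2)$. It preserves the positive form
\begin{equation*}
\varphi_0=dy_{123}+\sum dy_i\wedge(dq_0\wedge dq_i-dq_j\wedge dq_k).
\end{equation*}
We put
\begin{equation*}
t=|y|,\qquad x=|q|,\qquad r=\sqrt{t^2+x^2}.
\end{equation*}
The orbit space is the quadrant $t,x\geq0$. It has an \emph{associative edge} $x=0$, a \emph{coassociative edge} $t=0$, and a \emph{corner}.

On the principal orbit $L=S^2\times S^3$, let $\nu=y/t$ and $e=x^{-2}\im(\bar q\,dq)$. We then have the invariant forms $\theta=\sum\nu_ie_i$ and
\begin{align*}
A&=\sum\nu_i\,d\nu_j\wedge d\nu_k,& B&=\sum\nu_i\,e_j\wedge e_k,& P&=\sum d\nu_i\wedge e_i,\\
\omega_0&=P-2B-A,&\omega_1&=P-2B,&\omega_2&=P-A,
\end{align*}
as well as $\omega_3=-\sum\nu_i(d\nu_j\wedge e_k-d\nu_k\wedge e_j)$. The next lemma is proved in Appendix \ref{app}.

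\begin{lemma}\label{forms}
On $\ker\theta$, the forms $(\omega_1,\omega_2,\omega_3)$ are a standard triple, and $\omega_0$ is anti-self-dual with $\omega_0^2=-\omega_1^2=2A\wedge B$. Moreover,
\begin{equation}\label{struct}
d\theta=\omega_1,\quad d\omega_0=0,\quad d\omega_2=-2\theta\wedge\omega_3,\quad d\omega_3=2\theta\wedge\omega_2 .
\end{equation}
The equivariant map $\iota(\nu,q)=(-\nu,q\nu)$ preserves $\omega_2$ and changes the signs of $\theta$ and $\omega_0$.
\end{lemma}

\section{Torsion of an invariant $G_2$-structure}\label{secTors}

Let $u$ be a positive function on a domain $\Omega$ in the half-plane $\{(R,a):R>0\}$. Define $Q=u_R^2-u_a^2-R^2$ and
\begin{equation}\label{E}
\EE(u)=(u_a^2+R^2)u_{RR}-2u_Ru_au_{Ra}+(u_R^2-R^2)u_{aa}-Ru_R+\frac{R^2Q}{3u}.
\end{equation}

\begin{definition}
We say that $u$ is \emph{spacelike} if $Q>0$ and $u_R>0$. A spacelike function is a \emph{solution} if $\EE(u)=0$, a \emph{subsolution} if $\EE(u)\geq0$, and a \emph{supersolution} if $\EE(u)\leq0$.
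\end{definition}

The leading coefficients in (\ref{E}) have determinant $R^2Q$, so $\EE$ is elliptic at spacelike functions. In divergence form,
\begin{equation}\label{div}
-Q^{-3/2}\EE(u)=\partial_R\frac{u_R}{\sqrt Q}-\partial_a\frac{u_a}{\sqrt Q}-\frac{R^2}{3u\sqrt Q}.
\end{equation}
The equation is invariant under translations and reflections of $a$, and under the dilations $(R,a,u)\mapsto(\sigma R,\sigma a,\sigma^2u)$. Given a spacelike $u$, we define a $3$-form on $\Omega\times L$ by
\begin{equation}\label{phiu}
\varphi_u=d(R\omega_2+a\omega_0-\gamma\wedge\theta),\qquad \gamma=-\frac{u_a\,dR+u_R\,da}{\sqrt Q}.
\end{equation}
We also put
\begin{equation*}
N=(6u)^{-1/3},\qquad\Gamma=\sqrt{1+Q/R^2},\qquad h=\Gamma^{-2}(\gamma^2+R^{-2}du^2).
\end{equation*}

\begin{theorem}\label{reduction}
If $u$ is a solution, then $\varphi_u$ is a torsion-free $G_2$-structure. Its metric is
\begin{equation}\label{metric}
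g=N^2(h+4R^2\theta^2)+N^{-1}g_4,
\end{equation}
where $g_4$ is a metric on $\ker\theta\subset TL$ with volume form $\frac12\omega_1^2$. The standard generators $V_1,V_2,V_3$ of the first $Sp(1)$ factor satisfy $\varphi_u(V_1,V_2,V_3)=0$, and their Gram matrix has the eigenvalues
\begin{equation}\label{gram}
4N^2R^2,\qquad \frac{2(u_R-\sqrt Q)}{NR}\quad\text{(twice)}.
\end{equation}
\end{theorem}

\begin{proof}
The forms $\varepsilon^1=\gamma/\Gamma$ and $\varepsilon^2=du/(R\Gamma)$ are orthonormal for $h$. They define the area form $\vol_h=\varepsilon^{12}=RQ^{-1/2}dR\wedge da$ and a Hodge star $\ast$ on $\Omega$. Write $\sqrt Q=R\sinh\chi$, so that $\Gamma=\cosh\chi$, and write $(u_R,u_a)=R\Gamma(\cosh\vartheta,\sinh\vartheta)$. Then
\begin{equation}\label{frame}
\begin{split}
dR&=\sinh\vartheta\sinh\chi\,\varepsilon^1+\cosh\vartheta\,\varepsilon^2,\\
da&=-\cosh\vartheta\sinh\chi\,\varepsilon^1-\sinh\vartheta\,\varepsilon^2 .
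\end{split}
\end{equation}
By (\ref{div}), the equation $\EE(u)=0$ says that
\begin{equation}\label{dgamma}
-d\gamma=2RN^3\vol_h .
\end{equation}
Using (\ref{struct}), we therefore get
\begin{equation*}
\varphi_u=2RN^3\varepsilon^{12}\wedge\theta+\varepsilon^1\wedge\omega_1'+\varepsilon^2\wedge\omega_2'-2R\theta\wedge\omega_3,
\end{equation*}
where
\begin{equation*}
\omega_1'=\cosh\chi\,\omega_1-\sinh\chi\,(\cosh\vartheta\,\omega_0-\sinh\vartheta\,\omega_2),\qquad
\omega_2'=\cosh\vartheta\,\omega_2-\sinh\vartheta\,\omega_0 .
\end{equation*}
The triple $(\omega_1',\omega_2',\omega_3)$ is obtained from $(\omega_1,\omega_2,\omega_3)$ by two boosts for the wedge product, so it is standard. Let $g_4$ be its metric. Then $\varphi_u$ has the form (\ref{std}) with $(e^1,e^2,e^3)=N(\varepsilon^1,\varepsilon^2,2R\theta)$ and $(\sigma_1,\sigma_2,\sigma_3)=N^{-1}(\omega_1',\omega_2',\omega_3)$. This proves positivity and (\ref{metric}).

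From (\ref{stdpsi}) and $\ast\gamma=du/R$,
\begin{equation*}
\psi=\frac{\omega_1^2}{2N^2}+2N\,du\wedge\theta\wedge\omega_1+2NR\,(\ast dR\wedge\theta\wedge\omega_2+\ast da\wedge\theta\wedge\omega_0)-N\vol_h\wedge\,\omega_3 .
\end{equation*}
The sum of the first two terms is closed, because $d(N^{-2})=4N\,du$. Hence $d\psi=0$ is equivalent to
\begin{equation}\label{conserv}
d(NR\ast da)=0,\qquad d(NR\ast dR)=N\vol_h .
\end{equation}
Now (\ref{frame}) gives $R\ast da=u_a\gamma-\sqrt Q\,dR$ and $R\ast dR=-u_R\gamma-\sqrt Q\,da$. As multiples of $dR\wedge da$, we have
\begin{equation*}
d(N\gamma)=-\frac{dN}{du}\sqrt Q,\qquad du_a\wedge\gamma=-\partial_a\sqrt Q,\qquad du_R\wedge\gamma=-\partial_R\sqrt Q-\frac R{\sqrt Q},
\end{equation*}
where the first identity uses (\ref{dgamma}). Substituting these gives (\ref{conserv}).

The restriction of $\varphi_u$ to an orbit of the first $Sp(1)$ factor is invariant and exact, so it vanishes. The isotropy circle rotates $d\nu$ and $e$ simultaneously, and its quarter turn is a $g_4$-orthogonal complex structure with orientation $A\wedge B$. The corresponding Hermitian form is invariant, so it is a combination of $\omega_0,\dots,\omega_3$. It is also anti-self-dual, and hence equals
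\begin{equation*}
\pm R^{-1}(u_R\omega_0-u_a\omega_2-\sqrt Q\,\omega_1).
\end{equation*}
Since $d\nu(V_i)=0$ and the vectors $e(V_i)$ are orthonormal, the coefficient of $B$ gives (\ref{gram}).
\end{proof}

\begin{remark}
The equation $\EE(u)=0$ is the Euler--Lagrange equation of $\int u^{-1/3}\sqrt Q\,dR\,da$. This is the area of the graph of $u$ in the Lorentzian metric
\begin{equation}\label{lorentz}
G=u^{-1/3}R\,(da^2+R^{-2}du^2-dR^2).
\end{equation}
Thus the graph of a solution is a maximal surface. The functional arises from Hitchin's volume functional \cite{Hitchin} by a Legendre transform in $\gamma$.
\end{remark}

To describe the singular orbits we use the coordinates $(R,m)$, where $m=R+a+v$ for a constant $v$. The partial derivatives of $u$ in these coordinates are
\begin{equation*}
X=u_R-u_a,\qquad Y=u_a,\qquad\text{so that}\qquad Q=X^2+2XY-R^2 .
\end{equation*}
We identify the quadrant $R,m>0$ with the interior of the orbit space of $\RR^7$, and define $Z$, $K$, $f$ and $s$, by
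\begin{equation}\label{coords}
R=tx^2,\quad m=\tfrac23t^3,\quad u^2=R^3Z=\tfrac23R^3mK,\quad K=1-t^2f,\quad s=\frac{\sqrt Q}X .
\end{equation}
Subscripts on $Z$ will refer to the coordinates $(R,m)$. Dilations about the corner act by $f\mapsto\sigma^2f(\sigma\,\cdot)$. Let $T=t\partial_t$ and $D=\frac12x\partial_x$, so that $R\partial_R=D$ and $3m\partial_m=T-D$. With
\begin{equation*}
k=DK,\qquad b=K+\tfrac13k,\qquad l=K+\tfrac13(T-D)K,
\end{equation*}
we have
\begin{equation}\label{XY}
u=\tfrac23t^3x^3\sqrt K,\quad X=\frac{t^2xb}{\sqrt K},\quad Y=\frac{x^3l}{2\sqrt K},\quad s^2=1+\frac{x^2(bl-K)}{t^2b^2},
\end{equation}
and
\begin{equation}\label{gammatx}
s\gamma=2tx\,dx-2t^2dt+x^2(1-l/b)\,dt .
\end{equation}

\begin{example}\label{flat}
The function $u_0=(\frac23R^3m)^{1/2}$ has $K=s=1$, and it is a solution by (\ref{Zeq}) below. Modulo closed forms, $R\omega_2+a\omega_0$ equals $2RB-mA-dm\wedge\theta$. Hence
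\begin{equation*}
\varphi_{u_0}=-2d(\tfrac13t^3A+tx\,dx\wedge\theta-tx^2B)=-2\varphi_0 .
\end{equation*}
\end{example}

\begin{lemma}\label{extend}
Suppose that near a point of an edge, or near the corner, $f$ is a smooth function of $t^2$ and $x^2$, and that $K$, $b$ and $s^2$ are positive up to the boundary. Then $\varphi_u$ extends to a smooth $G_2$-structure on the corresponding open subset of $\RR^7$.
\end{lemma}

\begin{proof}
The functions $(bl-K)/t^2$ and $(b-l)/t^2$ are smooth. By (\ref{XY}) and (\ref{gammatx}), $\gamma$ differs from its flat value by $tx^2(F_1\,t\,dt+F_2\,x\,dx)$ with smooth $F_1,F_2$. The form $tx^2\theta$ is polynomial, so $\varphi_u+2\varphi_0$ is smooth. By (\ref{metric}), the volume form is $K^{1/3}/(sb)$ times the flat one. A limit of positive forms whose volume does not tend to zero is positive.
\end{proof}

We will need two other forms of the equation. For the second, we regard $f$ as an $O(7)\times O(6)$-invariant function on $\RR^{13}=\RR^7\times\RR^6$. The two factors have radii $t,x$ and Laplacians $\Delta',\Delta''$. The computations are given in Appendix \ref{app}.

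\begin{lemma}\label{equations}
Let $\zeta=RZ_R$, $\mu=Z_m$ and $\Pi(\mu)=(\mu-\frac13)(\mu-\frac23)$. Then
\begin{equation}\label{Zeq}
\begin{split}
\frac{8u^3}{R^6}\EE(u)={}&(R\mu^2+4Z)R^2Z_{RR}+\big(8Z-2(3Z+\zeta)\mu\big)R^2Z_{Rm}\\
&+R(3Z+\zeta)^2Z_{mm}+12Z\zeta-\tfrac43\zeta^2-\tfrac83R\zeta\mu-12RZ\,\Pi(\mu).
\end{split}
\end{equation}
Moreover, $\EE(u)$ is a negative multiple of
\begin{equation}\label{feq}
b^2\Delta'f+K\Delta''f+\alpha_1TDf+\alpha_2D^2f+\tfrac13t^2f_x^2+\alpha_0 .
\end{equation}
Here the $\alpha_i$ are polynomials in $t^2,f,Tf,Df$, and $\alpha_2=-\frac43(5f+Tf)$ modulo $t^2$. The leading coefficients in the variables $(t,x)$ have determinant $Kb^2s^2$. The linearization of (\ref{feq}) at $f=0$ is the Laplacian of $\RR^{13}$.
\end{lemma}

\section{Barriers}\label{secBar}

The last term of (\ref{E}) is strictly decreasing in $u$. Therefore a subsolution minus a supersolution has no positive interior maximum. We will refer to this as the \emph{comparison principle}. Our subsolutions will be $C^1$, and smooth away from rays along which they are joined to a strict subsolution $cR^2$. A smooth function that touches one of them from above on such a ray has Hessian at least that of $cR^2$. Thus the rays play no role in maximum principle arguments.

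For $\beta\geq0$, let
\begin{equation*}
S_1=\frac{\sinh(\sqrt{1+\beta}\,\tau)}{\sqrt{1+\beta}},\qquad S_2=\frac{\sinh(\sqrt\beta\,\tau)}{\sqrt\beta},
\end{equation*}
where $S_2=\tau$ if $\beta=0$. We define $w_\beta$ on the sector $0<m<R$ by
\begin{equation}\label{wbeta}
R=pS_1,\qquad R-m=pS_2,\qquad w_\beta=\tfrac12p^2(S_1S_1'-S_2S_2'),\qquad p,\tau>0,
\end{equation}
and put $w_\beta=\frac12\sqrt{1+\beta}\,R^2$ for $m\geq R$. For $0<\lambda<1$ we also define
\begin{equation*}
u_\lambda(R,m)=\lambda^{-1/2}w_0(R,\lambda m).
\end{equation*}
All these functions are homogeneous of degree $2$. We write $f[w]$ and $K[w]$ for the functions associated to $w$ by (\ref{coords}).

\begin{proposition}\label{barriers}
The functions $w_\beta$ and $u_\lambda$ are $C^1$ and nondecreasing in $m$. Except for $w_0$, they are spacelike. They have the following properties.
\begin{enumerate}
\item Near the coassociative edge, $f[w_\beta]$ and $f[u_\lambda]$ are smooth in $t^2$ and $x^2$. On this edge, $x^2f[w_\beta]=(3-4\beta)/5$ and $x^2f[u_\lambda]=3\lambda/5$.
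\item Each $u_\lambda$ is a strict subsolution. It is strictly decreasing in $\lambda$, and tends to $u_0$ as $\lambda\to0$.
\item The function $w_\beta$ is strictly increasing in $\beta$, and it is a strict subsolution if $0<\beta<\frac13$. Its even extension $w_\beta(R,R-|a|)$ to the sector $|a|<R$ is a strict subsolution, a solution, or a strict supersolution according as $0<\beta<\frac13$, $\beta=\frac13$, or $\beta>\frac13$.
\item For each $\beta>0$ we have $w_\beta\geq u_\lambda$ when $\lambda$ is close to $1$. For large $\beta$ we have $w_\beta\geq u_0$ on $m\leq R$.
\item There is $\beta_0\in(0,\frac13)$ such that for $\beta\leq\beta_0$, the function $Z=w_\beta^2/R^3$ satisfies
\begin{equation}\label{data}
Z_R>0,\qquad 3ZZ_{mm}<4\Pi(Z_m)
\end{equation}
off the ray $m=R$. In particular $w_\beta\leq u_0$.
\end{enumerate}
\end{proposition}

The proof is elementary, and we give it in Appendix \ref{app}. We fix $\beta_0$ from now on.

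\begin{remark}\label{touch}
Suppose that $u$ is a solution for which $f$ is smooth and $s>0$ up to the coassociative edge. Let $w$ be one of the strict barriers, lying below $u$ if it is a subsolution and above $u$ if it is a supersolution. Then $f\neq f[w]$ at every interior point, and also on the coassociative edge. Indeed, points of this edge are interior points of $\RR^{13}$, so the strong maximum principle applies to (\ref{feq}).
\end{remark}

\section{Dirichlet problem}\label{secDir}

We will use two results on maximal surfaces.

\begin{theorem}[{\cite[Theorems 3.1 and 4.1]{Bartnik}}]\label{bartnik}
Consider a smooth time-oriented Lorentzian manifold.
\begin{enumerate}
\item Let $S$ be a spacelike maximal hypersurface and $\tau$ a $C^2$ function. Suppose that $S\cap\{\tau\geq0\}$ is compact, is disjoint from $\partial S$, and lies in a compact set on which $\nabla\tau$ is timelike. Then the unit normal of $S$ is bounded on $\{\tau\geq\delta\}$. The bound depends only on $\delta>0$, and on bounds for the metric, for $\tau$, for their derivatives, and for $|\langle\nabla\tau,\nabla\tau\rangle|^{-1}$ near that compact set.
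\item Suppose that the manifold is globally hyperbolic. Let $S$ be an achronal hypersurface with precompact domain of dependence and acausal boundary. Then there is a maximal hypersurface with the same boundary, smooth and spacelike in the interior, which is a graph over $S$ along a given timelike vector field.
\end{enumerate}
\end{theorem}

Given $v>0$, $R_*>0$ and $0<\beta\leq\beta_0$, let
\begin{equation*}
\Omega=\{0<R<R_*,\ |a|<R+v\},\qquad W_\beta(R,a)=w_\beta(R,R+v-|a|).
\end{equation*}
Since $W_\beta$ is independent of $a$ for $|a|\leq v$, it is a subsolution on all of $\Omega$. It vanishes on the three lower sides of this trapezoid.

\begin{theorem}\label{dirichlet}
There is a unique solution $u\in C^\infty(\Omega)\cap C^0(\bar\Omega)$ with $u=W_\beta$ on $\partial\Omega$. It is even in $a$, it satisfies $W_\beta\leq u\leq u_0$, and it depends continuously on $\beta$ in $C^0$.
\end{theorem}

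\begin{proof}
We first solve the problem on $\Omega_j=\{1/j<R<R_*,\ |a|<R+v-1/j\}$. In (\ref{lorentz}), replace the coefficients $u^{-1/3}$ and $R$ by positive functions $\kappa(u)$ and $\varrho(R)$ that agree with them on the ranges of $W_\beta$ and $R$ over $\bar\Omega_j$, and are constant near infinity. This gives a globally hyperbolic metric on $\RR^3$, in which bounded sets have bounded domains of dependence.

A causal curve between two points over $\bar\Omega_j$ stays over $\bar\Omega_j$, and $W_\beta-u$ is strictly increasing along it because $W_\beta$ is spacelike. So the graph of $W_\beta$ is acausal. Theorem \ref{bartnik} gives a maximal disc $S_j$ with the same boundary and the same projection to the $(u,a)$-plane.

Let $n$ be the unit normal for $da^2+\varrho^{-2}du^2-dR^2$, and let $n_u=du(n)/\varrho$. The first variation in the directions $\partial_a$ and $\partial_R$ gives, in the induced metric,
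\begin{equation*}
\operatorname{div}(\kappa\varrho\nabla a)=0,\qquad\operatorname{div}(\kappa\varrho\nabla R)=\kappa\varrho'\,n_u^2 .
\end{equation*}
Let $\ell$ be a nonzero linear function of $R$ and $a$. Its ambient gradient has no $u$-component, so locally $|n_u|\leq C|\nabla\ell|$ and hence $|\Delta\ell|\leq C|\nabla\ell|$. By the strong maximum principle, the interior of $S_j$ lies over the convex set $\Omega_j$, where the metric is $G$. By the Hartman--Wintner theorem \cite{HW}, a critical point of $\ell$ would be isolated and of negative index, with at least four arcs of a level set issuing from it. This level set meets $\partial S_j$ in only two points, so it would enclose a region, contrary to the maximum principle. Thus no $\ell$ has a critical point, and the interior of $S_j$ projects to $\Omega_j$ by a proper local diffeomorphism. It is therefore the graph of a function $u_j$ with $Q>0$. The boundary values force $\partial_Ru_j>0$. By comparison,
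\begin{equation*}
W_\beta\leq u_j\leq u_{j+1}\leq u_0(R,R+v-|a|).
\end{equation*}

Now consider a compact subset of $\Omega\cap\{a\leq0\}$. Choose $\lambda$ with $u_\lambda<w_\beta$. On the spacetime, the function
\begin{equation}\label{time}
\tau=u-u_\lambda(R,m)-\epsilon-\Lambda(R-R_1)_+^4-\Lambda(m-m_1)_+^4
\end{equation}
has timelike gradient, since increasing $X$ and $Y$ preserves $Q>0$. We may smooth it slightly. For suitable $R_1<R_*$, $m_1$ and small $\epsilon>0$, it is uniformly positive on $S_j$ over the given set. For large $\Lambda$, the upper barrier shows that $S_j\cap\{\tau\geq0\}$ lies over a fixed compact subset of $\Omega$. Theorem \ref{bartnik} then bounds the normals of $S_j$. By symmetry the same holds for $a\geq0$. So, as graphs over the $(u,a)$-plane, the $S_j$ satisfy uniform local $C^\infty$ estimates.

Suppose that a limit surface were tangent to $\partial_u$ at some point. Then some $\ell$ would have a critical point there. An isolated critical point of negative index would persist on $S_j$, so $\ell$ would be locally constant. The set of such points on that $u$-line would then be open and closed, which contradicts the barriers. Hence $\nabla u_j$ is locally bounded, and $u_j$ converges smoothly to a solution $u$.

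The barriers and the inequality $u_j(R,a)\leq W_\beta(R_*,a)$ give the boundary values. Uniqueness and continuous dependence follow from the comparison principle, since $u+c$ is a supersolution for $c>0$.
\end{proof}

We call these functions \emph{Dirichlet solutions}. The class of all of them is invariant under dilations.

\begin{proposition}\label{mono}
On the half $a\leq0$, a Dirichlet solution satisfies
\begin{equation}\label{ineq}
Y\geq0,\qquad RX+mY\leq2u,\qquad RX\geq\tfrac32u .
\end{equation}
Equivalently, $Z$ is nondecreasing in $m$, $K$ is nonincreasing along rays from the corner, and $Z$ is nondecreasing in $R$.
\end{proposition}

\begin{proof}
For the first inequality, compare $u(R,a)$ with $u(R,2a_0-a)$ on $\{a<a_0\}$, where $a_0<0$. For the second, let $\sigma>1$. The solution $\sigma^2u(R/\sigma,m/\sigma)$ lies above the corresponding dilate of $W_\beta$. In the coordinates $(R,m)$, that dilate is $W_\beta$ with $v$ replaced by $\sigma v$, so it lies above $W_\beta$. Hence the dilate of $u$ lies above $u$, and we differentiate at $\sigma=1$.

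For the third inequality, suppose that
\begin{equation*}
u(R,m)-(R/R')^{3/2}u(R',m),\qquad R\leq R'\leq R_*,
\end{equation*}
has a positive supremum $c$. It is attained with $(R,m)\in\Omega$ and $R<R'$. Put $\tilde Z=(u-c)^2/R^3$. Then $\tilde Z(R_1,m_1)\leq Z(R_2,m_1)$ for all $(R_1,R_2,m_1)$ near $(R,R',m)$ with $R_2\leq R_*$, and equality holds at that point. In particular, $\tilde Z_R=0$, and the two functions have the same $m$-derivative $\mu$.

Let $z$ be the least number with $\nabla^2\tilde Z\leq z\,dm^2$ at $(R,m)$; the local inequality shows that it exists. Since $u-c$ is a strict subsolution, (\ref{Zeq}) with $\zeta=0$ gives $3Zz>4\Pi(\mu)$. If $R'<R_*$, then $Z_R=0$ and $\nabla^2Z\geq z\,dm^2$ at $(R',m)$, and (\ref{Zeq}) gives the opposite inequality. If $R'=R_*$, then $z$ is at most the second derivative of the boundary values of $Z$, taken on the constant side at a junction. This contradicts (\ref{data}). On the half $a>0$ we use here that $\Pi(\mu)\geq\Pi(|\mu|)$.
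\end{proof}

In the notation of (\ref{XY}), we have shown that for $a\leq0$,
\begin{equation}\label{ineq2}
k\geq0,\qquad l\geq0,\qquad k+l\leq K\leq1 .
\end{equation}
Therefore $K\leq b\leq\frac43K$ and $bl\leq K^2-\frac23Kk$, so $s\leq1$. The inequality $s^2>0$ gives $K(1-K)+\frac23Kk<b^2t^2/x^2$ and $l>K/b-bt^2/x^2$. Together with (\ref{ineq2}), these imply
\begin{equation}\label{edgebd}
|1-K|+|1-b|+|1-l|\leq\frac{Ct^2}{r^2},\qquad |f|+|Tf|+|Df|\leq\frac C{r^2},
\end{equation}
with an absolute constant $C$.

\section{Regularity at the singular orbits}\label{secReg}

We work on the half $a\leq0$, and use the reflection to handle neighborhoods of the line $a=0$. We begin with a lower bound near the associative edge.

\begin{lemma}\label{hopf}
Suppose that a Dirichlet solution satisfies $u\geq w_{\beta'}$ on $\{r\leq\rho\}$, where $\beta'>0$ and $\rho^3\leq\min(v,R_*)$. Then $K\geq c(\beta')\min(1,\rho^3/m)$ on $\{a\leq0\}$.
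\end{lemma}

\begin{proof}
We may take $\rho=1$. On the rectangle $R\leq\frac1{100}$, $\frac15\leq m\leq\frac25$ we have $Z\geq\frac14(1+\beta')R$. Consider $\tilde Z=c_1R+z(m)$, where $c_1=\frac14(1+\frac12\beta')$ and $z\geq0$ is a bump function supported in $(\frac15,\frac25)$. For $\tilde Z$, the right-hand side of (\ref{Zeq}) is at least
\begin{equation*}
R\tilde Z\left(\tfrac{32}3c_1-\tfrac83-C\|z\|_{C^2}\right).
\end{equation*}
This is positive for small $z$. The comparison argument needs only one of the two functions to be spacelike, so it gives $Z\geq\tilde Z$. Thus $Z(R,\frac3{10})\geq c$ for small $R$, and the claim follows from Proposition \ref{mono}.
\end{proof}

\begin{proposition}\label{local}
Let $U$ be a bounded, relatively open subset of the closed $(t,x)$-quadrant without the corner. Suppose that a Dirichlet solution has $R<R_*/2$ on $U$, and $K\geq\max(c,K[u_\lambda])$ on $U\cap\{a\leq0\}$. Then $f$ is smooth, as a function on $\RR^{13}$, at the points of $U\cap\{a\leq0\}$. At such points in a compact subset of $U$, the function $1/s$ and all derivatives of $f$ are bounded in terms of that subset, $U$, $c$ and $\lambda$.
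\end{proposition}

\begin{proof}
Away from the edges, $\nabla u$ is bounded by (\ref{ineq}). Theorem \ref{bartnik} and the function (\ref{time}), with a larger $\lambda$, bound $Q$ from below. The equation is then uniformly elliptic, and interior estimates apply.

We next bound $s$ from below near the coassociative edge. After a dilation, consider the point $(t,x)=(\delta,1)$ with $\delta$ small. There $f\leq f_1<\frac35$, where $f_1$ depends on $\lambda$. On the spacetime, use the coordinates $\hat t=t/\delta$, $\hat x=(x-1)/\delta$ and $F=\hat t^5f$. From (\ref{coords}),
\begin{equation*}
\frac{da^2+R^{-2}du^2-dR^2}{4t^4}=dt^2+dx^2-f\,d(tx)^2-\frac x{3t}d(tx)\,d(t^2f)+\frac{x^2}{36K}d(t^2f)^2 .
\end{equation*}
Hence, as $\delta\to0$, a constant multiple of $G$ converges smoothly on $\{\hat t>0\}$ to
\begin{equation*}
\hat t^4\left(d\hat t^2+d\hat x^2-\frac{d\hat t\,dF}{3\hat t^4}\right).
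\end{equation*}
In this metric, $\bar F(\hat t,\hat x)-F$ has timelike gradient wherever
\begin{equation*}
\frac{\bar F_{\hat t}}{3\hat t^4}+\frac{\bar F_{\hat x}^2}{36\hat t^8}<1 .
\end{equation*}
Take $\bar F=f_2\hat t^5-(\hat t-2)_+^6-\epsilon(1+\hat x^2)$ with $f_1<f_2<\frac35$. For small $\epsilon$, the inequality holds on the compact set $\{\bar F\geq0\}$, and $\bar F(1,0)>f_1$. Since $F\geq0$ on our surface, Theorem \ref{bartnik} applies to $\tau=\bar F-F$. It bounds the normal at the given point, and hence bounds the area element in the coordinates $(\hat t,\hat x)$ from below. That area element is comparable to $s$.

Now consider either edge, and let $d$ be the distance to it in $\RR^{13}$. Near the coassociative edge put $H=f$. Near the associative edge put $H=K^{2/3}$; this substitution removes the term $\frac13t^2f_x^2$ from (\ref{feq}). In the second case $s^2=1+O(x^2)$. By (\ref{edgebd}) and Lemma \ref{equations}, in both cases $H$ is bounded and satisfies
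\begin{equation}\label{linear}
a^{ij}\partial_i\partial_jH=O(1)\qquad\text{on }\{d>0\},
\end{equation}
with bounded, uniformly elliptic coefficients. Moreover $a^{ij}\partial_i\partial_j(1/d)<0$ for small $d$, because $\Delta't^{-1}=-4t^{-3}$ and $\Delta''x^{-1}=-3x^{-3}$.

We may therefore apply the weak Harnack inequality \cite[Theorem 9.22]{GT}, on balls that meet the edge, to smooth concave truncations of $H-\inf H+\epsilon/d$ and $\sup H-H+\epsilon/d$. Letting $\epsilon\to0$ gives the usual decay of oscillation, so $H\in C^\alpha$ up to the edge. The gradient estimate for uniformly elliptic equations in two variables \cite[Theorem 12.4]{GT}, applied on discs of radius $d/2$ in the quadrant, gives $d\,|\nabla H|\leq Cd^\alpha$.

It follows that the $a^{ij}$ extend continuously. Indeed, at $t=0$ they involve only $f$ and $Tf$, and at $x=0$ they involve only $K$ and $DK$. The $W^{2,p}_{\rm loc}$ solution of (\ref{linear}) on a ball, with the boundary values of $H$, equals $H$ by the maximum principle with the barriers $\pm\epsilon/d$. Thus $f\in W^{2,p}$ for all $p$. The Schauder estimates for (\ref{feq}) complete the proof.
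\end{proof}

\begin{lemma}\label{eps}
There is $\epsilon_0>0$ with the following property. Suppose that $v\geq1$, $R_*\geq2$ and $r^2f\leq\epsilon_0$ on $\{r\leq1\}$. Then $f$ is smooth on the ball $\{r\leq\frac12\}\subset\RR^{13}$, and there $1/s$ and all derivatives of $f$ have absolute bounds.
\end{lemma}

\begin{proof}
For small $\epsilon_0$ we have $K\geq\max(\frac12,K[u_{1/2}])$. Proposition \ref{local}, applied to dilates, bounds $r^{j+2}|\nabla^jf|$ on $\{r\leq\frac34\}$. By interpolation, these quantities are small for $j\leq3$. Hence (\ref{feq}) can be read as a linear equation for $f$, whose operator is close to $\Delta$ in the scale-invariant sense.

On $\RR^{13}$, both $r^{-1/2}$ and $r^{-5}$ are strict supersolutions of such an operator. Since $0\leq f\leq r^{-2}$, the maximum principle gives $f\leq Cr^{-1/2}+\epsilon r^{-5}$ for every $\epsilon>0$. Thus $r^j|\nabla^jf|\leq Cr^{-1/2}$ for $j\leq2$, and the nonlinear terms in (\ref{feq}) are $O(r^{-1})$. It follows that $f\in W^{2,12}\subset L^\infty$. Repeating the last step gives $\Delta f\in L^\infty$, so $f\in W^{2,p}$ for all $p$, and the Schauder estimates apply. Finally, $s^2=1+O(x^2)$ near the corner.
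\end{proof}

\begin{proposition}\label{corner}
Every Dirichlet solution has smooth $f$ near the corner. For a sequence of Dirichlet solutions that satisfy the hypothesis of Lemma \ref{hopf} with fixed $\rho$ and $\beta'$, the estimates near the corner are uniform along a subsequence.
\end{proposition}

\begin{proof}
It is enough to prove the second statement. By Propositions \ref{barriers} and \ref{local} and Lemma \ref{hopf}, a subsequence converges smoothly on a punctured ball of $\RR^{13}$, with scale-invariant bounds. Since $r^2f$ is nondecreasing along rays, the blow-ups of the limit converge to a homogeneous solution $u_\infty$. It is smooth up to both edges, it has $K\geq c$, and $u_\lambda\leq u_\infty\leq u_0$ for some $\lambda$.

Let $\lambda_*$ be the infimum of such $\lambda$. If $\lambda_*>0$, then $f[u_\infty]$ and $f[u_{\lambda_*}]$ agree somewhere on the closed arc $r=1$. This cannot happen at $x=0$, where $K[u_{\lambda_*}]=0$, and it cannot happen elsewhere by Remark \ref{touch}. So $u_\infty=u_0$.

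Therefore $r^2f<\epsilon_0$ on some small arc $r=r_0$, first for the limit and then for all late terms of the subsequence. By monotonicity the same holds for $r\leq r_0$, and Lemma \ref{eps} applies after a dilation.
\end{proof}

By Lemma \ref{extend}, $\varphi_u$ now extends over the singular orbits in the half $a\leq0$. The map $(R,a)\mapsto(R,-a)$, combined with $\iota$, preserves $\varphi_u$. In the coordinates $(y,q)$, this map is smooth across the associative edge. Hence each Dirichlet solution defines a smooth manifold $M_u$ with a torsion-free $G_2$-structure. Its orbit space has two corners, joined by one associative edge, and two coassociative edges. The associative edge gives a $3$-sphere, which is the fixed set of the first $Sp(1)$ factor. On each hemisphere $\{\frac23t^3\leq v\}$ the form $\varphi_u$ restricts to $-2\,dy_{123}$, so the sphere has volume $8\pi v$.

\section{Complete metrics}\label{secComp}

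Let $o\in M_u$ be the fixed point in the half $a\leq0$. We extend $t$, $x$ and $r$ from that half to all of $M_u$ by reflection.

\begin{lemma}\label{geom}
There are absolute constants $c$ and $C$ such that on the principal orbits of $M_u$,
\begin{equation}\label{lip}
|\nabla t|+|\nabla x|\leq C,\qquad|\nabla u^{1/6}|\geq c .
\end{equation}
If $R_*\geq C\rho^3$, then the ball $B(o,\rho)$ is relatively compact and has volume at least $c\rho^7$.
\end{lemma}

\begin{proof}
From (\ref{frame}),
\begin{equation*}
R^2|c_1dR+c_2dm|_h^2=(Yc_1-Xc_2)^2+R^2(c_1^2+2c_1c_2).
\end{equation*}
Using (\ref{XY}) and $l+b\leq2K$, we get
\begin{equation*}
R\,|dm|_h=X,\qquad R^2\,|2\,d\log x|_h^2=1+\frac{x^2}{t^2}\left(\frac{(l+b)^2}{4K}-1\right)\leq1 .
\end{equation*}
Since $N^{-1}=4^{1/3}txK^{1/6}$, this gives the first bound. Next, $|\nabla u|=R\Gamma/N$, and $R^2\Gamma^2\geq\max(R^2,X^2)\geq\frac32u$. This gives the second. Relative compactness follows because $R\leq r^3$.

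Following the gradient of $u$ from a point near $o$, we reach the level $u=\rho^6$ within distance $C\rho$. In the orbit space, take an arc of this level curve of length $\rho$, and flow it to the level $2\rho^6$. The region swept out lies within distance $C\rho$ of $o$, so on it $t,x\leq C\rho$. As $u\leq t^3x^3$, we also have $x\geq c\rho$, and so $\Gamma^2\leq1+2t^2/x^2\leq C$.

The volume form pushes forward to a constant multiple of $N\Gamma^{-2}\gamma\wedge du$. By (\ref{dgamma}), the integral of $\gamma$ over the arc increases under the flow, and initially $\int N\gamma\geq\rho$. So the region has volume at least $c\rho^7$. It remains to replace $\rho$ by $\rho/C$.
\end{proof}

We now choose the boundary values so as to fix a scale.

\begin{lemma}\label{normal}
For all $v>0$ and $R_*\geq4$ there is $\beta\in(0,\beta_0]$ for which the Dirichlet solution satisfies $u\geq W_{\beta_0}$ on $\{r\leq1\}$, with $f=f[w_{\beta_0}]$ at some point of the closed arc $\{r=1,\ a\leq0\}$.
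\end{lemma}

\begin{proof}
The set of $\beta$ for which the inequality holds is closed in $(0,\beta_0]$ and contains $\beta_0$. Since $u_R>R$, on the line $a=-v$ we have
\begin{equation*}
u\leq\tfrac12R^2+\tfrac12(\sqrt{1+\beta}-1)R_*^2 .
\end{equation*}
So the set contains no small $\beta$, and we take its least element. Suppose that $f<f[w_{\beta_0}]$ on the whole arc. By Proposition \ref{local}, this persists for slightly smaller $\beta$. The comparison principle on $\{r<1\}$ then contradicts minimality.
\end{proof}

We call such solutions \emph{normalized}. Outside $\{r\leq1\}$ we have no uniform lower bound for $s$. The next estimate does not need one.

\begin{proposition}\label{curv}
Consider a sequence of normalized solutions with $R_*\to\infty$ and $v\to v_\infty\in[0,\infty)$. Along a subsequence, the curvature is uniformly bounded on $B(o,\rho)\cap\{r\geq\delta\}$ for all $\rho,\delta>0$. If $v_\infty>0$, the same holds with $\delta=0$.
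\end{proposition}

\begin{proof}
Section \ref{secReg} gives the bounds on $\{\delta\leq r\leq\frac34\}$. Lemma \ref{hopf} and Proposition \ref{local} also give them near the rest of the associative edge.

Suppose that they fail elsewhere. By the usual point selection, there are points $p_j$ at bounded distance from $o$ such that $\kappa_j=|\mathrm{Riem}|(p_j)\to\infty$, and $|\mathrm{Riem}|\leq4\kappa_j$ on balls about $p_j$ whose radii in the metric $\kappa_jg$ tend to infinity. By Lemma \ref{geom} and the Bishop--Gromov inequality, there is no collapse. So the metrics $\kappa_jg$ subconverge smoothly to a complete, non-flat manifold with a torsion-free $G_2$-structure. We may assume that $(t,x)(p_j)\to(t_\infty,x_\infty)$, and then $x_\infty>0$. By (\ref{lip}), the functions $t$ and $x$ converge to constants on the limit.

By (\ref{gram}), (\ref{ineq}) and (\ref{edgebd}), the Gram matrix of the $V_i$ is bounded above and below near $p_j$. The fields $\kappa_j^{-1/2}V_i$ therefore converge to linearly independent Killing fields, again denoted $V_i$, with $\varphi(V_1,V_2,V_3)=0$. We claim that $\Theta=\sum|V_i|^2$ is constant on the limit. Given this, Bochner's formula $\Delta\Theta=2\sum|\nabla V_i|^2$ shows that the $V_i$ are parallel. They lie in no quaternion subalgebra, so they generate $\mathbb{O}$, and the limit is flat. This is a contradiction.

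To prove the claim, note that before taking the limit,
\begin{equation*}
\Theta=4N^2R^2+\frac{4(u_R-\sqrt Q)}{NR}=4^{1/3}K^{-1/3}\left(x^2+2x^2l+4t^2b(1-s)\right).
\end{equation*}
If $t_\infty=0$, then $K,b,l\to1$ by (\ref{edgebd}), and the claim follows.

Suppose that $t_\infty>0$. Then $R$ and $u$ tend to positive constants, and $u_R,u_a$ are bounded. The surface $\Omega\times\{\mathrm{pt}\}$ through $p_j$ meets the orbits orthogonally, so it is totally geodesic. After rescaling, these surfaces converge to a complete surface $\Sigma$. By (\ref{frame}), (\ref{dgamma}) and (\ref{conserv}), the functions $R$, $a$ and $u$ have bounded gradient and bounded Laplacian for $h$. Subtract their values at $p_j$ and multiply by $\kappa_j^{1/2}$. They then subconverge in $C^1$ to Lipschitz harmonic functions $\hat R,\hat a,\hat u$ on $\Sigma$, with $|\nabla\hat u|\geq c$.

On the universal cover of $\Sigma$, the function $\hat u$ and its conjugate define a conformal local diffeomorphism to $\mathbb{C}$. It is uniformly bi-Lipschitz on tangent spaces, so by completeness it is a diffeomorphism. By Liouville's theorem, $\hat R$ and $\hat a$ are affine in this coordinate. But (\ref{frame}) gives
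\begin{equation*}
\frac{\langle dR,du\rangle}{|du|^2}=\frac{u_R}{u_R^2-u_a^2},\qquad\frac{\langle da,du\rangle}{|du|^2}=\frac{-u_a}{u_R^2-u_a^2}.
\end{equation*}
Hence $u_R$ and $u_a$ converge to constants, and so does $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $v>0$, and let $R_*\to\infty$ through normalized solutions. By Lemma \ref{geom} and Proposition \ref{curv}, a subsequence of $(M_u,o)$ converges smoothly to a complete manifold $(M_v,g_v)$. It has a torsion-free $G_2$-structure and an action of $SO(4)$. We may take the approximating embeddings to be equivariant \cite{GK}. The associative sphere has bounded diameter by Section \ref{secReg}, so it persists in the limit. The volume bound follows from Lemma \ref{geom} and the Bishop--Gromov inequality.

The function $u$ is determined by the metric on the orbits, so it passes to the limit, together with (\ref{lip}). It vanishes precisely on the singular orbits. A downward gradient line of $u$ has length at most $Cu^{1/6}$. The gradient flow is therefore a deformation retraction of the orbit space onto its boundary, and so this boundary is connected. It is not a circle, because compact parts of it embed in the boundary of $M_u/SO(4)$. Thus the orbit space is a half-plane whose boundary consists of the associative edge and two coassociative edges.

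This half-plane is exhausted by regions cut off by disjoint arcs that join the two coassociative edges. We can take the first region to correspond to a tubular neighborhood of the associative sphere. The region between two consecutive arcs corresponds to a collar. Since vector bundles over $S^3$ are trivial, $M_v\cong S^3\times\RR^4$, and (2) holds.

The algebra of parallel octonion sections is $SO(4)$-invariant. If it is not $\RR$, then at $o$ it contains the summand $\im\HH$, which is tangent to the associative sphere. That sphere is totally geodesic, so it would have a parallel frame, which is impossible. This proves (1).

We turn to (3). On $\{r<1\}$ the limit is still given by a solution $u\geq W_{\beta_0}$. The function $f$ is real analytic there, by (\ref{feq}). Remark \ref{touch} shows that
\begin{equation}\label{scale}
\max_{r=\rho,\ a\leq0}\left(f-f[w_{\beta_0}]\right)
\end{equation}
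is negative for $\rho<1$. It tends to $0$ as $\rho\to1$, by Lemma \ref{normal} and the bound (\ref{edgebd}) on the radial derivative of $f$.

The functions $R$, $u$ and $\pm da$ are determined by $\varphi$ and the action, by (\ref{phiu}) and (\ref{metric}). Since the holonomy is $G_2$, a homothety preserves $\varphi$ up to a constant factor. An equivariant homothety from $M_v$ to $M_{v'}$ thus identifies the two functions $f$ up to a dilation. This holds near the corner, and hence by analyticity on the common part of the regions $r<1$. The behavior of (\ref{scale}) forces the dilation to be trivial. Then $v=v'$ by (2).

Nearby homomorphisms from a compact group to a Lie group are conjugate. So a Riemannian manifold has only countably many isometric $SO(4)$-actions up to conjugacy. Each homothety class therefore contains only countably many $g_v$, and (3) follows.

Finally, let $v_j\to0$. We apply Proposition \ref{curv} to a diagonal sequence of normalized solutions. This gives a complete limit, with smooth convergence on $\{r>0\}$. Lemma \ref{hopf} with $\rho^3=v_j$, together with $u\geq w_0$, gives $K\geq c$ on the half $m\leq R+v_j$. By Proposition \ref{local} applied to dilates, the metrics are uniformly equivalent to the Euclidean metric on each half of $\{r\leq\frac12\}$. Hence $\{r=0\}$ is a single point of the limit.

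Near this point, the limit is given by an even solution on the sector $|a|<R$. By monotonicity along rays, its blow-ups converge to an even homogeneous solution $u_\infty$. This is smooth up to the edges, and satisfies $w_{\beta_0}\leq u_\infty\leq u_0$ for $a\leq0$. We now increase $\beta$ from $\beta_0$ in the lower barrier $w_\beta$, and decrease $\beta$ from a large value in the upper barrier $w_\beta$. Proposition \ref{barriers} and Remark \ref{touch} give $u_\infty=w_{1/3}$.

The tangent cone is therefore a cone over a smooth, simply connected nearly K\"ahler $6$-manifold of cohomogeneity one. On the coassociative edge the metric is $4^{1/3}(s^{-2}dx^2+x^2g_{S^3})$, with $s^2=1-\frac53x^2f[w_{1/3}]=\frac49$. So the link has a singular orbit $S^3$ of radius $\frac23$. This radius determines the invariant nearly K\"ahler metric \cite[Section 4]{FH}, and $\frac23$ is its value for the homogeneous $S^3\times S^3$. The limit space is not a cone, because (\ref{scale}) still tends to $0$ as $\rho\to1$, while $f[w_{1/3}]<f[w_{\beta_0}]$ on the closed arc. This proves (4).
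\end{proof}

\section{Concluding remarks}

Several questions about the metrics $g_v$ remain open. We have not shown that $g_v$ is unique, or that it depends continuously on $v$. We have also not identified the tangent cone at infinity. The degenerate function $u=\frac12R^2$ corresponds to the product of a line and the conifold, and we expect this product to be the tangent cone for every $v$. It is also natural to expect that $v^{-2/3}g_v$ tends to the Bryant--Salamon metric as $v\to0$.

The method does not apply directly to compact manifolds with holonomy $G_2$, since these have no continuous symmetries. It also requires $R$ and $a$ to be coordinates on the orbit space. For orbit spaces with more edges, the maximal surface should acquire singular curves along which $dR\wedge da$ vanishes. An existence theory for such surfaces would be a natural next step towards an analog of Yau's theorem in the presence of symmetry.

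\appendix

\section{Proofs of identities}\label{app}

\begin{proof}[Proof of Lemma \ref{forms}]
We have $de_i=-2e_j\wedge e_k$. Computing at $\nu=(0,0,1)$ gives
\begin{equation*}
d\theta=P-2B,\quad dA=0,\quad dP=2\,dB=-2\theta\wedge\omega_3,\quad d\omega_3=2\theta\wedge(P-A),
\end{equation*}
and hence (\ref{struct}). At the same point, let
\begin{equation*}
\zeta_1=\tfrac1{\sqrt2}(d\nu_1+i\,d\nu_2),\qquad\zeta_2=\sqrt2\,(e_1-ie_2)-i\bar\zeta_1 .
\end{equation*}
Then $\omega_1=\frac i2\sum\zeta_n\wedge\bar\zeta_n$ and $\omega_2+i\omega_3=\zeta_1\wedge\zeta_2$, while $\omega_0=\omega_1-i\zeta_1\wedge\bar\zeta_1$. By (\ref{struct}), the flow $q\mapsto qe^{\tau\nu}$ fixes $\theta$ and $\omega_0$, and rotates $(\omega_2,\omega_3)$ through the angle $2\tau$. The map $\nu\mapsto-\nu$ changes the signs of $\theta$, $\omega_0$ and $\omega_2$. Composing it with the flow at $\tau=\frac\pi2$ gives $\iota$.
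\end{proof}

\begin{proof}[Proof of Lemma \ref{equations}]
In the coordinates $(R,m)$,
\begin{equation*}
\EE(u)=(Y^2+R^2)\partial_RX+2(R^2-XY)\partial_mX+X^2\partial_mY-R(X+Y)+\frac{R^2Q}{3u}.
\end{equation*}
Substituting $u^2=R^3Z$ gives (\ref{Zeq}). Now put $Z=\frac23mK$, so that $\zeta=\frac23mk$ and $\mu=\frac23l$. Write $l=1-t^2n$, where $n=\frac13(5+T-D)f$. Dividing (\ref{Zeq}) by $-\frac49m^2t^2x^2$ gives $K\Delta''f+\frac13t^2f_x^2+t^{-2}\Phi$, where
\begin{align*}
\Phi={}&l^2(D^2-D)f+(12K-6bl)Dn+3b^2(T+2-D)n\\
&-4l\,Df-12K(l-\tfrac12)n .
\end{align*}
If we set $K=b=l=1$, then $\Phi$ becomes $(T^2+5T)f=t^2\Delta'f$. In general, each of $K,b,l$ differs from $1$ by $t^2$ times a linear function of $f,Tf,Df$, and the coefficient of $T^2f$ is $b^2$. This gives (\ref{feq}), with
\begin{equation*}
t^2\alpha_1=4K-2b(l+b),\qquad t^2\alpha_2=(l+b)^2-4K .
\end{equation*}
The determinant is $b^2(K+\frac14x^2\alpha_2)-\frac1{16}t^2x^2\alpha_1^2=Kb^2s^2$.
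\end{proof}

\begin{proof}[Proof of Proposition \ref{barriers}]
We take $v=0$, so that $a=m-R$. Put
\begin{equation*}
I=S_1S_1'-S_2S_2',\quad J=S_1'S_2-S_1S_2',\quad H=S_1^2-S_2^2,\quad z=S_2/S_1 .
\end{equation*}
Then $J'=S_1S_2$, $H'=2I$ and $I'=2(S_1^2+\beta H)$. The function $z$ decreases from $1$ to $0$, so (\ref{wbeta}) parametrizes the sector. For $u=w_\beta$ we find
\begin{equation*}
u_R=pS_1',\qquad u_a=pS_2',\qquad Q=\beta p^2H=\beta(R^2-a^2).
\end{equation*}
Also $u_R\partial_R-u_a\partial_a=\partial_\tau$, and the area element is $pJ\,dp\,d\tau$. The initial assertions follow from these formulas and, for $u_\lambda$, from part 2 below.

\begin{enumerate}
\item The functions $m/R=\frac16\tau^2+\dots$ and $K=1-\frac1{20}(3-4\beta)\tau^2+\dots$ are analytic in $\tau^2$. Also $K[u_\lambda](m/R)=K[w_0](\lambda m/R)$. This gives the claim.

\item For $\beta=0$ write $S=\sinh\tau$ and $C=\cosh\tau$, so that $I=SC-\tau$ and $J=\tau C-S$. We have
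\begin{equation}\label{el}
3I<4S(C-1),\qquad2(S-\tau)<J .
\end{equation}
For the first, the difference has derivative $2(C-1)^2$. The second follows from the power series. The first inequality says that $Z_R>0$ for $w_0$. So $K[w_0]$ decreases strictly from $1$ as $m/R$ increases, and this gives the dependence on $\lambda$.

The function $u_\lambda$ satisfies $\lambda X^2+2XY=R^2$, so $Q=(1-\lambda)X^2$. By (\ref{div}), it is a strict subsolution if and only if
\begin{equation*}
\partial_R(Y/X)<\frac{R^2}{3uX},
\end{equation*}
where the derivative is taken at fixed $m$. Both sides scale in the same way with $\lambda$, so it is enough to check this for $w_0$. For $m\geq R$ it is clear. For $m<R$ we have $Y/X=1/(C-1)$ and $p\,\partial_R\tau=-(S-\tau)/J$. The inequality becomes $3I(S-\tau)<2S(C-1)J$, which follows from (\ref{el}).

\item If $\beta'>\beta$, the reverse Cauchy--Schwarz inequality shows that $w_{\beta'}-w_\beta$ increases along the $\tau$-curves of $w_\beta$. This gives the monotonicity. For $m\geq R$ we have $\EE(w_\beta)=R^2Q/(3u)>0$. For $m<R$, put
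\begin{equation*}
\xi=\frac I{S_1\sqrt H},\qquad\eta=\frac J{S_2\sqrt H}.
\end{equation*}
By (\ref{div}), $\EE(w_\beta)$ has the sign of $I/H+2S_1^2/(3I)-J'/J$. This is the sign of
\begin{equation*}
\Xi=\xi+\frac2{3\xi}-\frac1\eta .
\end{equation*}
Let a dot denote $S_1^{-1}\sqrt H\,\partial_\tau$. Using $HS_1'=S_1I-S_2J$, $HS_2'=S_2I-S_1J$ and $I^2-J^2=H(S_1^2+\beta H)$, we obtain
\begin{gather*}
\dot\xi=z^2\eta(\xi-2\eta),\qquad\dot\eta=1+\eta^2-2\xi\eta,\qquad\xi\geq1,\\
(1-3\beta)(1-z^2)=4-3\xi^2+z^2(3\eta^2-1).
\end{gather*}
At a zero of $\Xi$ we have $\eta<1$ and
\begin{equation*}
3\eta^2-1=\frac{(4-3\xi^2)(3\xi^2-1)}{(3\xi^2+2)^2},\qquad
\dot\Xi=\frac{4-3\xi^2}{9\xi^2}\left(1+3\xi^2-z^2\eta^2(3\xi^2-2)\right).
\end{equation*}
So at such a point $\dot\Xi$ has the sign of $1-3\beta$. Near $\tau=0$,
\begin{equation*}
\xi^2=\tfrac43\left(1-\tfrac1{15}(1-3\beta)\tau^2+\dots\right),\qquad
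\eta^2=\tfrac13\left(1+\tfrac1{15}(1-3\beta)\tau^2+\dots\right).
\end{equation*}
For $\beta\neq\frac13$, therefore, $\Xi$ starts with the sign of $1-3\beta$ and keeps it. By continuity, $\Xi=0$ for $\beta=\frac13$.

Near $a=0$, the even extension is $\frac12\sqrt{1+\beta}\,R^2-\frac12\sqrt\beta\,a^2+o(a^2)$. So at $a=0$,
\begin{equation*}
\EE=\beta R^2\left(\frac2{3\sqrt{1+\beta}}-\sqrt\beta\right),
\end{equation*}
which again has the sign of $1-3\beta$.

\item On the closed arc $\{r=1,\ m\leq2R\}$ we have $f[w_\beta]<f[w_0]$, and $f[u_\lambda]\to f[w_0]$ uniformly as $\lambda\to1$. For $m\geq2R$ the comparison is explicit. For the second claim, $w_1\geq u_0$ near the edge by part 1, and so $w_\beta\geq u_0$ there for all $\beta\geq1$. Away from the edge we use $w_\beta\geq\frac12\sqrt\beta\,(R^2-a^2)$, which follows from $I^2\geq\beta H^2$.

\item First let $\beta=0$ and $R=1$. We have already seen that $Z_R>0$. Put $\mu=Z_m=I/S^3$ and $n=1/(3\mu)$. Since $2S^3\geq3I$, we have $n\geq\frac12$. Using $u_{aa}=-C/J$ and $I\geq2J$,
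\begin{gather*}
3ZZ_{mm}=-\tfrac34\mu^2\left(\frac{IC}J-2\right)\leq-\tfrac32\mu^2(C-1),\\
4\Pi(\mu)=-4\mu^2(1-n)(2n-1)\geq-2\mu^2(2n-1).
\end{gather*}
It remains to see that $2n-1<\frac34(C-1)$, that is, $8S^3<3I(1+3C)$. The difference vanishes at $0$ and has derivative $3S(SC+2S-3\tau)>0$.

For every $\beta$, the functions $RZ_R/Z$ and $4\Pi(Z_m)-3ZZ_{mm}$ are analytic in $\tau^2$ and vanish at $\tau=0$. By part 1, their coefficients of $\tau^2$ are positive multiples of $3-4\beta$. So (\ref{data}) holds for small $\beta$ on any given bounded range of $\tau$. As $\tau\to\infty$, uniformly for $\beta\leq\frac13$, we have $RX/u\to2$ and $Z_m\to0$. Since $u_{aa}<0$, we also have $3ZZ_{mm}\leq\frac32Z_m^2$. Hence (\ref{data}) holds for large $\tau$ as well. For $m>R$ it is immediate. Finally, $Z_R>0$ and $K\to1$ as $m/R\to0$ give $w_\beta\leq u_0$.
\end{enumerate}
\end{proof}

\begin{thebibliography}{99}
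\bibitem{AS} V.~Apostolov and S.~Salamon, {\it K\"ahler reduction of metrics with holonomy $G_2$}, Comm. Math. Phys. {\bf 246} (2004) 43--61.
\bibitem{AT} B.~Aslan and F.~Trinca, {\it On $G_2$ manifolds with cohomogeneity two symmetry}, arXiv:2306.03569.
\bibitem{Bara} D.~Baraglia, {\it Moduli of coassociative submanifolds and semi-flat $G_2$-manifolds}, J. Geom. Phys. {\bf 60} (2010) 1903--1918.
\bibitem{Bartnik} R.~Bartnik, {\it Regularity of variational maximal surfaces}, Acta Math. {\bf 161} (1988) 145--181.
\bibitem{BGGG} A.~Brandhuber, J.~Gomis, S.~Gubser and S.~Gukov, {\it Gauge theory at large $N$ and new $G_2$ holonomy metrics}, Nuclear Phys. B {\bf 611} (2001) 179--204.
\bibitem{Bryant} R.~L. Bryant, {\it Metrics with exceptional holonomy}, Ann. of Math. {\bf 126} (1987) 525--576.
\bibitem{BS} R.~L. Bryant and S.~Salamon, {\it On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. {\bf 58} (1989) 829--850.
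\bibitem{CR} R.~Conlon and F.~Rochon, {\it New examples of complete Calabi--Yau metrics on $\mathbb{C}^n$ for $n\geq3$}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021) 259--303.
\bibitem{Don} S.~K. Donaldson, {\it Adiabatic limits of co-associative Kovalev--Lefschetz fibrations}, Progr. Math. {\bf 324} (2017) 1--29.
\bibitem{FG} M.~Fern\'andez and A.~Gray, {\it Riemannian manifolds with structure group $G_2$}, Ann. Mat. Pura Appl. {\bf 132} (1982) 19--45.
\bibitem{FH} L.~Foscolo and M.~Haskins, {\it New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$}, Ann. of Math. {\bf 185} (2017) 59--130.
\bibitem{FHN1} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, {\it Infinitely many new families of complete cohomogeneity one $G_2$-manifolds}, J. Eur. Math. Soc. {\bf 23} (2021), arXiv:1805.02612.
\bibitem{FHN2} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, {\it Complete noncompact $G_2$-manifolds from asymptotically conical Calabi--Yau 3-folds}, Duke Math. J. {\bf 170} (2021) 3323--3416.
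\bibitem{FHN3} L.~Foscolo, M.~Haskins and J.~Nordstr\"om, {\it Complete noncompact $G_2$-manifolds with ALC asymptotics}, arXiv:2604.14704.
\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, {\it Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Grig} S.~Grigorian, {\it $G_2$-structures and octonion bundles}, Adv. Math. {\bf 308} (2017) 142--207.
\bibitem{GK} K.~Grove and H.~Karcher, {\it How to conjugate $C^1$-close group actions}, Math. Z. {\bf 132} (1973) 11--20.
\bibitem{HS} R.~Hardt and L.~Simon, {\it Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. {\bf 362} (1985) 102--129.
\bibitem{HW} P.~Hartman and A.~Wintner, {\it On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. {\bf 75} (1953) 449--476.
\bibitem{Hitchin} N.~J. Hitchin, {\it The geometry of three-forms in six and seven dimensions}, arXiv:math/0010054.
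\bibitem{Joyce} D.~D. Joyce, {\it Compact manifolds with special holonomy}, Oxford University Press, 2000.
\bibitem{KL} S.~Karigiannis and J.~D. Lotay, {\it Deformation theory of $G_2$ conifolds}, Comm. Anal. Geom. {\bf 28} (2020) 1057--1210.
\bibitem{LM} T.~Langlais and V.~F. Majewski, {\it Degenerations of exotic Calabi--Yau metrics through Atiyah's flop}, arXiv:2609.08978.
\bibitem{Li} Y.~Li, {\it A new complete Calabi--Yau metric on $\mathbb{C}^3$}, Invent. Math. {\bf 217} (2019) 1--34.
\bibitem{Sz} G.~Sz\'ekelyhidi, {\it Degenerations of $\mathbb{C}^n$ and Calabi--Yau metrics}, Duke Math. J. {\bf 168} (2019) 2651--2700.
\bibitem{Yau} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation. I}, Comm. Pure Appl. Math. {\bf 31} (1978) 339--411.
\end{thebibliography}

\end{document}
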